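\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\title{On the Lee--Yang Theorem for Vector Spins}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\pf}[1]{\medskip\noindent{\bf Proof of #1}: }

\begin{document}

\maketitle

\noindent{\bf Abstract}: A ferromagnet with $N$-component spins can be obtained from an infinitely divisible permanental vector by repeated size-biasing. We use this to prove the Lee--Yang theorem for the classical $N$-vector model and for the lattice $|\varphi|^4$ field, for every $N$ and every finite ferromagnetic graph. For isotropic interactions on general graphs, it was known for $N\le 3$. The proof shows that convolution with a Gaussian field whose covariance is a Green function preserves the absence of zeros in a tube over Lorentz cones.

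\bigskip
\noindent{\bf Keywords}: Lee--Yang theorem, $O(N)$ model, permanental vector, infinite divisibility, Green function, hyperbolic polynomial.

\bigskip
\noindent{\bf AMS subject classification}: 82B20, 60E07, 60G15, 32A60.

\section{Introduction}

The $N$-vector model on a finite set $E$ places a unit vector $\sigma_x$ of $\R^N$ at each point $x$. Its partition function in a field of strength $z$ along the unit vector $\varepsilon_0$ is
$$
Z(z)=\int \exp\Big\{\sum_{x<y}J_{xy}\,\sigma_x\cdot\sigma_y+z\sum_x\varepsilon_0\cdot\sigma_x\Big\}\prod_x d\sigma_x ,\qquad J_{xy}\ge 0 .
$$
The Lee--Yang problem asks whether all the zeros of $Z$ are purely imaginary. A positive answer rules out a singularity of the free energy in a nonzero field.

Lee and Yang \cite{LY} proved this for $N=1$. Their theorem was extended to other one-component spins by Simon and Griffiths \cite{SG} and by Newman \cite{N1}. The cases $N=2$ and $N=3$ follow from the work of Asano \cite{A}, Suzuki and Fisher \cite{SF}, and Dunlop and Newman \cite{DN}. For $N=3$ the argument passes through the quantum Heisenberg model. Lieb and Sokal \cite{LS} gave a general theorem for $N\le2$, and a theorem for every $N$ when the interaction is sufficiently anisotropic. To our knowledge the isotropic case $N\ge4$ has remained open on general graphs (see \cite{LS}, \cite{FR}). For one-dimensional chains and even $N$ we refer to Kozitsky \cite{K}.

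We solve the problem here for every $N$. The field may depend on the site and may have transverse components. The result also covers the $|\varphi|^4$ field, and all interactions whose longitudinal part dominates the transverse part in operator norm.

Our setting is related to the work of Eisenbaum and Kaspi \cite{EK} on permanental processes. Extending a criterion of Bapat \cite{B}, they characterize the infinitely divisible permanental vectors as those whose kernel is, up to a diagonal scaling, the Green function of a Markov process. They also read Dynkin's isomorphism theorem as a description of the size-biased vector. Section 4 relies on their existence result and their conditioning computation. Green functions and size-biasing also appear in our main proof. If $\psi_x=|\varphi_x|^2$ is the squared length of a Gaussian ferromagnet, then size-biasing many times by each $\psi_x$ forces the spins onto spheres. This reduces the problem to the Gaussian convolution of a polynomial. Since the covariance is a Green function, the Chapman--Kolmogorov equation splits this convolution into elementary steps with nonnegative coefficients. We show that such steps always push a double zero in the direction that keeps the zeros real.

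The link between $O(N)$ models and Markov paths is classical, see \cite{BFS}. Treating a Gibbs weight as a differential operator on functions without zeros in a tube is the method of Lieb and Sokal. That the backward heat flow preserves real zeros in one variable is also classical, see de Bruijn \cite{dB}. The new step is a version of this fact for the wave operators produced by an isotropic interaction.

The paper is organized as follows. Section 2 states the result for size-biased Gaussian fields. Section 3 gives the Lee--Yang theorem and two consequences. Section 4 extends it to permanental vectors which are not sums of Gaussian squares. Section 5 studies Gaussian convolution of stable polynomials. Section 6 contains the proofs of the results of Sections 2, 3 and 4. Section 7 closes with a question on the index.

\section{Size-biased permanental vectors}\label{S2}

Throughout, $E=\{1,\dots,n\}$. Except in Sections 4 and 7, $N$ is a positive integer. We write $w\in\C^N$ as $(w^0,w^\perp)\in\C\times\C^{N-1}$, and we set $\varepsilon_0=(1,0)$. The product $w\cdot w'$ is bilinear, $|\cdot|$ is the Euclidean norm and $\|\cdot\|$ is the operator norm. The fields will range over the open convex set
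$$
\Omega_N=\{h\in(\C^N)^E:\ \re h_x^0>|\im h_x^\perp|\ \hbox{ for every } x\in E\}.
$$

\begin{Definition}
A {\bf ferromagnetic interaction} is a family $(J_{xy})_{x,y\in E}$ of real $N\times N$ matrices such that $J_{xx}=0$, $J_{yx}=J_{xy}^t$ and
$$
J_{xy}=\begin{pmatrix}J^0_{xy}&0\\0&J^\perp_{xy}\end{pmatrix},\qquad \|J^\perp_{xy}\|\le J^0_{xy}.
$$
It is {\bf isotropic} if $J_{xy}=J^0_{xy}I$ for all $x,y$.
\end{Definition}

Fix such an interaction, and real numbers $k_x$ for which $K=\hbox{diag}(k_x)-J^0$ is positive definite. Set $K^\perp=\hbox{diag}(k_xI)-J^\perp$. This matrix is positive definite too, since $v\cdot K^\perp v\ge\sum_{x,y}K_{xy}|v_x||v_y|$. Let $(\varphi_x,x\in E)$ be the centered Gaussian field with values in $\R^N$ and covariance
\begin{equation}\label{cov}
\Gamma=G\oplus G^\perp,\qquad G=K^{-1},\quad G^\perp=(K^\perp)^{-1}.
\end{equation}
We set $\psi_x=|\varphi_x|^2$. In the isotropic case, for $\alpha=\hbox{diag}(\alpha_x)\ge0$,
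\begin{equation}\label{perm}
\E\Big[\exp\Big\{-\frac12\sum_x\alpha_x\psi_x\Big\}\Big]=|I+\alpha G|^{-N/2}.
\end{equation}
Thus $\psi$ is a permanental vector with kernel $G$ and index $2/N$, in the terminology of \cite{EK}. It is infinitely divisible because $K$ is an $M$-matrix.

Let ${\cal P}$ be the set of real polynomials in one variable with a positive leading coefficient and all their zeros in $(-\infty,0]$. It contains the positive constants.

\begin{Theorem}\label{T1}
For every family $(P_x,x\in E)$ in ${\cal P}$ and every $h\in\Omega_N$,
$$
\E\Big[\prod_xP_x(\psi_x)\ \exp\Big\{\sum_xh_x\cdot\varphi_x\Big\}\Big]\neq0 .
$$
\end{Theorem}

The choice $P_x(t)=t^{j_x}$ corresponds to size-biasing $j_x$ times at each site $x$. The proof is given in Section \ref{S6}.

\section{The Lee--Yang theorem}\label{S3}

For each $x\in E$, let $\nu_x$ be one of the following measures on $\R^N$:
\begin{itemize}
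\item[{\bf (i)}] the uniform probability on the sphere with center $0$ and radius $r_x>0$;
\item[{\bf (ii)}] the measure $\exp\{-\lambda_x|\sigma|^4-m_x|\sigma|^2\}\,d\sigma$, with $\lambda_x>0$ and $m_x\in\R$.
\end{itemize}
For a ferromagnetic interaction $J$, we set
$$
Z(h)=\int\exp\Big\{\sum_{x<y}\sigma_x\cdot J_{xy}\sigma_y+\sum_xh_x\cdot\sigma_x\Big\}\prod_x\nu_x(d\sigma_x).
$$
Here is our main result.

\begin{Theorem}\label{T2}
For every $N\ge1$, every finite set $E$ and every ferromagnetic interaction, $Z(h)\ne0$ for all $h\in\Omega_N$.
\end{Theorem}

\noindent{\bf Remark \ref{T2}.1}: For diagonal matrices $J_{xy}=\hbox{diag}(J^0_{xy},\dots,J^{N-1}_{xy})$, our assumption reads $J^0_{xy}\ge\max_j|J^j_{xy}|$. For $N=3$ this is the condition of Suzuki and Fisher. It includes the isotropic interactions, which the anisotropy condition of \cite{LS} excludes when $N\geq 3$.

\medskip
Denote by $\langle\,\cdot\,\rangle$ the expectation in zero field. The next corollary answers the question of the introduction. Its last assertion is Newman's Gaussian inequality \cite{N2}, which now holds for every $N$.

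\begin{Corollary}\label{C1}
Let $X=\sum_x\rho_x\sigma_x^0$, with $\rho_x\ge0$ for every $x$. There exist positive numbers $\theta_j$, with $\sum_j\theta_j^{-2}<\infty$, such that
\begin{equation}\label{prod}
\langle e^{zX}\rangle=\prod_j\Big(1+\frac{z^2}{\theta_j^2}\Big),\qquad z\in\C .
\end{equation}
In particular $\langle X^{2k}\rangle\le(2k-1)!!\,\langle X^2\rangle^k$ for every $k\ge1$.
\end{Corollary}

Consider now unit spins on $\Z^d$, with an isotropic, translation invariant and summable ferromagnetic interaction. Let $Z_\Lambda(z)$ be the partition function of a cube $\Lambda$, with free boundary conditions and field $z\varepsilon_0$. It is classical that the pressure $f(z)=\lim_{\Lambda\uparrow\Z^d}|\Lambda|^{-1}\log Z_\Lambda(z)$ exists for real $z$.

\begin{Corollary}\label{C2}
For every $N$, every $d$ and every temperature, the restriction of $f$ to $(0,\infty)$ extends to a holomorphic function on $\{\re z>0\}$.
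\end{Corollary}

\section{Permanental vectors with a real index}\label{S4}

Add a point $a$ to $E$. Let $g$ be a symmetric positive definite matrix indexed by $E\cup\{a\}$, whose inverse has nonpositive off-diagonal entries. By infinite divisibility \cite[Sections 3 and 4]{EK}, for every real $N>0$ there exists a positive vector $(\psi_x,x\in E\cup\{a\})$ satisfying (\ref{perm}) with $g$ in place of $G$. When $N$ is not an integer there is no field $\varphi$, but conditioning on $\psi_a$ can replace the external field. The value of $\psi_a$ plays the role of $z^2$.

\begin{Theorem}\label{T3}
Let $(P_x,x\in E)$ be a family in ${\cal P}$. The function
$$
\pi(r)=\E\Big[\prod_{x\in E}P_x(\psi_x)\ \Big|\ \psi_a=r\Big],\qquad r>0,
$$
has a polynomial version. If $N$ is a positive integer, or any real number with $N\ge2n+1$, then this polynomial belongs to ${\cal P}$.
\end{Theorem}

\section{Gaussian convolution of stable polynomials}\label{S5}

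Let $V=\R^d$, and let $C\subset V$ be a nonempty open convex cone whose closure contains no line.

\begin{Definition}
A real polynomial $p$ on $V$ is {\bf stable} if $p(\xi)\neq0$ whenever $\im\xi\in C$. A symmetric bilinear form $H$ on $V$ is {\bf Lorentzian} if, for all $u\in C$ and $v\in V$,
\begin{equation}\label{lor}
H(u,u)>0\quad\hbox{and}\quad H(u,u)H(v,v)\le H(u,v)^2 .
\end{equation}
\end{Definition}

By Hurwitz's theorem, a nonzero limit of stable polynomials of bounded degree is stable. A homogeneous stable polynomial does not vanish on $C$. If $p$ is stable and $e\in C$, then $s\mapsto p(\xi+se)$ has only real zeros for every real $\xi$.

Recall that a real homogeneous polynomial $q$ is {\it hyperbolic} with respect to $e$ if $q(e)\neq0$ and $s\mapsto q(\xi+se)$ has only real zeros for every real $\xi$. It is {\it strictly} hyperbolic if these zeros are simple whenever $\xi\notin\R e$. We use two published results.
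\begin{itemize}
\item (G\aa rding \cite{G}) If $q$ is hyperbolic with respect to $e$, then it is hyperbolic with respect to every point of the connected component of $\{q\ne0\}$ that contains $e$.
\item (Nuij \cite{Nu}) Every polynomial hyperbolic with respect to $e$ is a limit of polynomials of the same degree which are strictly hyperbolic with respect to $e$.
\end{itemize}

\begin{Proposition}\label{P1}
Let $A$ be a real symmetric $d\times d$ matrix such that $\tr(AH)\ge0$ for every Lorentzian $H$. Set $L=\frac12\sum_{j,k}A_{jk}\partial_j\partial_k$. If $p$ is stable, then $e^{-tL}p$ is stable for every $t\ge0$.
\end{Proposition}

The matrix $A$ need not be semidefinite. The exponential is a finite sum on polynomials, and it leaves the part of highest degree unchanged.

\pf{Proposition \ref{P1}}
Let $m$ be the degree of $p$. We may assume $m\ge2$. Fix $e\in C$ and write $D_e$ for the derivative along $e$. For a polynomial $q$ of degree $m$, let $q^{\rm top}$ be its part of degree $m$, and set $\hat q(\xi,\tau)=\tau^mq(\xi/\tau)$. Thus $\hat q(\xi,0)=q^{\rm top}(\xi)$.

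\smallskip
{\it Step 1: a criterion.} We claim that $q$ is stable if and only if $q^{\rm top}$ does not vanish on $C$ and $\hat q$ is hyperbolic with respect to $(e,0)$.

If $q$ is stable, so is $q^{\rm top}=\lim_{\lambda\to\infty}\lambda^{-m}q(\lambda\,\cdot)$. Both polynomials then have only real zeros on the real lines with direction $e$, which gives the two conditions. Conversely, $C\times\{0\}$ is connected and contained in $\{\hat q\neq0\}$. By G\aa rding's theorem $\hat q$ is hyperbolic with respect to $(v,0)$ for every $v\in C$. Hence $q(\xi+iv)\ne0$ for real $\xi$.

\smallskip
{\it Step 2: approximation.} Choose a linear form $\ell$ which is positive on $\overline C\setminus\{0\}$. For $\epsilon>0$ the invertible map $\xi\mapsto\xi+\epsilon\ell(\xi)e$ sends $\overline C\setminus\{0\}$ into $C$. Composing $p$ with it, we get a stable polynomial whose top part does not vanish on $\overline C\setminus\{0\}$. By compactness of the unit sphere, this property of the top part survives small perturbations.

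Nuij's theorem and Step 1 now show that $p$ is a limit of stable polynomials $q$ of degree $m$ for which $\hat q$ is strictly hyperbolic with respect to $(e,0)$. Fix such a $q$ and a number $\delta>0$. Set
$$
L_\delta=L+\tfrac{\delta}{2}D_e^2,\qquad q_t=e^{-tL_\delta}q .
$$
It is enough to prove that every $q_t$ is stable. Indeed we can then let $\delta\to0$ and $q\to p$, and the limit $e^{-tL}p$ is not zero.

\smallskip
{\it Step 3: the first collision.} Strict hyperbolicity of $\hat q_t$ only has to be checked on the unit sphere of a complement of $\R(e,0)$, which is compact. It is therefore an open condition in $t$. Suppose that it fails at some positive time, and let $t_0>0$ be the first one.

By continuity of the zeros, $\hat q_{t_0}$ is still hyperbolic. Since $q_t^{\rm top}=q^{\rm top}$, Step 1 shows that $q_t$ is stable for $0\le t\le t_0$. A multiple zero of $\hat q_{t_0}$ cannot occur on a line contained in $\{\tau=0\}$, because $\hat q_t$ does not depend on $t$ there. Hence there is a real point $\xi_0$ such that $s\mapsto q_{t_0}(\xi_0+se)$ vanishes at $0$ to an order $k\ge2$.

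Set $u_t=D_e^{k-2}q_t$. If $\im\xi\in C$ and $t\le t_0$, the polynomial $s\mapsto q_t(\xi+se)$ has degree $m$ and all its zeros lie in $\{\im s<0\}$. By the Gauss--Lucas theorem, $u_t$ is stable for $t\le t_0$. Moreover $\partial_tu_t=-L_\delta u_t$, and $s\mapsto u_{t_0}(\xi_0+se)$ vanishes at $0$ to order exactly $2$.

\smallskip
{\it Step 4: the collision is impossible.} Let $U$ be the first nonzero homogeneous term in the Taylor expansion of $u_{t_0}$ at $\xi_0$, and let $j$ be its degree. The polynomial $U(v)=\lim_{\lambda\downarrow0}\lambda^{-j}u_{t_0}(\xi_0+\lambda v)$ is stable. In particular $U(e)\ne0$, which forces $j=2$.

Thus $U(v)=\frac12H(v,v)$, where $H$ is the Hessian of $u_{t_0}$ at $\xi_0$. Replacing $q$ by $-q$ if necessary, we may assume that $U>0$ on $C$. For $u\in C$ and real $v$, the quadratic $s\mapsto U(v+su)$ has real zeros. This is (\ref{lor}), so $H$ is Lorentzian. Consequently
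$$
\kappa:=L_\delta u_{t_0}(\xi_0)=\tfrac12\tr(AH)+\tfrac\delta2H(e,e)>0 .
$$
As $\eta\downarrow0$ we have $u_{t_0-\eta}=u_{t_0}+\eta L_\delta u_{t_0}+O(\eta^2)$, and therefore
$$
\eta^{-1}u_{t_0-\eta}(\xi_0+\sqrt\eta\,s\,e)\longrightarrow\kappa+\tfrac12H(e,e)s^2
$$
locally uniformly in $s\in\C$. The left side has only real zeros, since $u_{t_0-\eta}$ is stable. The limit has two nonreal zeros. This contradicts Hurwitz's theorem.

Hence $\hat q_t$ is strictly hyperbolic for all $t\ge0$, and $q_t$ is stable by Step 1. $\Box$

\bigskip
We now take $V=(\R^N)^E$ and the product of Lorentz cones
$$
C=\{\xi:\ \xi_x^0>|\xi_x^\perp|\ \hbox{ for every }x\in E\}.
$$
The next lemma is the place where the Markov structure of the covariance (\ref{cov}) is used.

\begin{Lemma}\label{L1}
We have $\|G^\perp(x,y)\|\le G(x,y)$ for all $x,y$. Moreover the matrix $A=G\oplus(-G^\perp)$ satisfies $\tr(AH)\ge0$ for every Lorentzian $H$.
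\end{Lemma}

\pf{Lemma \ref{L1}}
Set $T_t=e^{-tK}$ and $T^\perp_t=e^{-tK^\perp}$. For $c\ge\max_xk_x$, the entries of $cI-K$ are nonnegative and dominate the norms of the blocks of $cI-K^\perp$. Expanding the exponentials of these two matrices gives
$$
\|T_t^\perp(x,y)\|\le T_t(x,y).
$$
Integration in $t$ gives the first assertion. By symmetry and the semigroup property,
\begin{align*}
G(x,y)&=\int_0^\infty\sum_{z\in E}T_{t/2}(x,z)\,T_{t/2}(y,z)\,dt,\\
G^\perp(x,y)&=\int_0^\infty\sum_{z\in E}T^\perp_{t/2}(x,z)\,T^\perp_{t/2}(y,z)^t\,dt .
\end{align*}

Consider numbers $\rho_x$ and real $(N-1)\times(N-1)$ matrices $R_x$ with $\|R_x\|\le\rho_x$. Define vectors $u,v_1,\dots,v_{N-1}$ of $V$ by $u_x=(\rho_x,0)$ and $(v_j)_x=(0,R_x\varepsilon_j)$, where $(\varepsilon_j)$ is the canonical basis of $\R^{N-1}$. By the two formulas above, it suffices to prove that
\begin{equation}\label{key}
\sum_{j=1}^{N-1}H(v_j,v_j)\le H(u,u).
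\end{equation}
Replacing $\rho_x$ by $\rho_x+\epsilon$ and letting $\epsilon\to0$, we may assume that $u\in C$.

Write $H(u,w)=\sum_x(b_x^0w_x^0+b_x^\perp\cdot w_x^\perp)$. By (\ref{lor}) this linear form does not vanish on $C$, and it is positive at $u$. It is therefore nonnegative on $\overline C$, which means that $|b_x^\perp|\le b_x^0$ for every $x$. Using (\ref{lor}) again, we obtain
\begin{align*}
H(u,u)\sum_jH(v_j,v_j)&\le\sum_jH(u,v_j)^2=\Big|\sum_xR_x^tb_x^\perp\Big|^2\\
&\le\Big(\sum_x\rho_xb_x^0\Big)^2=H(u,u)^2 .
\end{align*}
This proves (\ref{key}). $\Box$

\bigskip
For $\xi\in(\C^N)^E$ define $w(\xi)$ by $w(\xi)_x=(-i\xi_x^0,\xi_x^\perp)$. Then $w(\xi)\in\Omega_N$ if and only if $\im\xi\in C$. Let ${\cal S}_N$ be the set of polynomials $Q$ on $(\C^N)^E$ which do not vanish on $\Omega_N$ and for which $Q(w(\xi))$ has real coefficients.

\begin{Corollary}\label{C3}
If $Q\in{\cal S}_N$ and $t\ge0$, then $w\mapsto\E[Q(w+\sqrt t\,\varphi)]$ belongs to ${\cal S}_N$.
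\end{Corollary}

\pf{Corollary \ref{C3}}
This polynomial is $\exp\{\frac t2\,\partial_w\cdot\Gamma\partial_w\}Q$. In the variables $\xi$ we have $\partial_{w^0}=i\partial_{\xi^0}$ and $\partial_{w^\perp}=\partial_{\xi^\perp}$. The operator thus becomes $e^{-tL}$, with $A=G\oplus(-G^\perp)$. Lemma \ref{L1} allows us to apply Proposition \ref{P1}. $\Box$

\section{Proofs of Sections \ref{S2}, \ref{S3} and \ref{S4}}\label{S6}

\pf{Theorem \ref{T1}}
Set $Q(w)=\prod_xP_x(w_x\cdot w_x)$. We first check that $Q\in{\cal S}_N$. Let $[u,v]=u^0v^0-u^\perp\cdot v^\perp$. For $w=w(\xi)$ we have $w_x\cdot w_x=-[\xi_x,\xi_x]$, so that $Q(w(\xi))$ has real coefficients.

Write $\xi_x=u+iv$ with $v^0>|v^\perp|$, and suppose that $w_x\cdot w_x$ is real. Then $[u,v]=0$, which implies $|u^0|\le|u^\perp|$. Hence
$$
w_x\cdot w_x=[v,v]-[u,u]>0 .
$$
So $w_x\cdot w_x\notin(-\infty,0]$ on $\Omega_N$, and $Q\in{\cal S}_N$.

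The Gaussian translation formula gives
\begin{equation}\label{shift}
\E\big[Q(\varphi)e^{h\cdot\varphi}\big]=e^{h\cdot\Gamma h/2}\ \E\big[Q(\Gamma h+\varphi)\big]
\end{equation}
for real $h$, and for complex $h$ by analytic continuation. Let $h\in\Omega_N$. By Lemma \ref{L1}, and since $G(x,x)>0$,
$$
|\im(\Gamma h)_x^\perp|\le\sum_yG(x,y)|\im h_y^\perp|<\sum_yG(x,y)\re h_y^0=\re(\Gamma h)^0_x .
$$
Thus $\Gamma h\in\Omega_N$. By Corollary \ref{C3}, the right side of (\ref{shift}) is not zero. $\Box$

\pf{Theorem \ref{T2}}
We approximate each $\nu_x$ by measures
$$
\nu_x^{(j)}(d\sigma)=P_x^{(j)}(|\sigma|^2)\,e^{-k_x^{(j)}|\sigma|^2/2}\,d\sigma,\qquad P_x^{(j)}\in{\cal P},\quad k_x^{(j)}\to\infty .
$$
We need weak convergence to $\nu_x$, together with
\begin{equation}\label{ui}
\limsup_{j\to\infty}\int e^{c|\sigma|^2}\nu_x^{(j)}(d\sigma)<\infty\qquad\hbox{for every }c>0 .
\end{equation}

In case (i), take $k^{(j)}_x=2j/r_x^2$ and $P_x^{(j)}(t)=c_jt^j$, where $c_j$ normalizes the mass to $1$. Then $j|\sigma|^2/r_x^2$ has the gamma law with parameter $j+N/2$. Hence $\nu^{(j)}_x\to\nu_x$. The integral in (\ref{ui}) equals $(1-cr_x^2/j)^{-j-N/2}$ for large $j$, and it converges.

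In case (ii), set $a_j=\sqrt{2\lambda_x/j}$. Take $P_x^{(j)}(t)=(1+a_jt)^j$ and $k_x^{(j)}=2(ja_j+m_x)$. With $t=|\sigma|^2$, the density converges pointwise to $\exp\{-\lambda_xt^2-m_xt\}$. Fix $b>0$. We have $\log(1+u)\le u-\frac{u^2}{2(1+u)}$ for $u\ge0$. Hence, as soon as $a_j\le b$,
$$
j\log(1+a_jt)-ja_jt\le-\frac{\lambda_xt^2}{1+bt}\le-\frac{\lambda_x}{b}\,t+\frac{\lambda_x}{b^2}.
$$
Since $b$ can be taken arbitrarily small, we get (\ref{ui}), and the weak convergence follows by dominated convergence.

Let $Z_j$ be the partition function built with the measures $\nu_x^{(j)}$. For large $j$ the matrix $\hbox{diag}(k_x^{(j)})-J^0$ is positive definite. Then $Z_j(h)$ is a positive multiple of the expectation in Theorem \ref{T1}, and it does not vanish on $\Omega_N$. By weak convergence and (\ref{ui}), $Z_j\to Z$ locally uniformly. The set $\Omega_N$ is connected, and $Z>0$ at its real points. Hurwitz's theorem shows that $Z$ does not vanish on $\Omega_N$. $\Box$

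\pf{Corollary \ref{C1}}
If $\re z>0$ and $\epsilon>0$, the field $h_x=z(\rho_x+\epsilon)\varepsilon_0$ belongs to $\Omega_N$. Let $\epsilon\to0$. By Theorem \ref{T2} and Hurwitz's theorem, $F(z)=\langle e^{zX}\rangle$ has no zero in $\{\re z>0\}$. The reflection $\sigma_x^0\mapsto-\sigma_x^0$, applied at all sites, shows that $F$ is even. So its zeros are purely imaginary.

The tails of the measures $\nu_x$ show that the order of $F$ is at most $4/3$. As a function of $z^2$, $F$ therefore has order less than $1$, and (\ref{prod}) is its Hadamard factorization. The product is dominated, coefficient by coefficient, by
$$
\exp\Big\{z^2\sum_j\theta_j^{-2}\Big\}=\exp\{z^2\langle X^2\rangle/2\}.
$$
This gives the moment inequality. $\Box$

\pf{Corollary \ref{C2}}
By Theorem \ref{T2}, $Z_\Lambda^{1/|\Lambda|}$ has a holomorphic branch on $\{\re z>0\}$ which is positive on $(0,\infty)$ and has no zero. Its modulus is at most $\exp\{|z|+\sum_yJ^0_{0y}\}$, and it converges to $e^{f}$ on $(0,\infty)$. By the theorems of Vitali and Hurwitz, it converges on the half-plane to a holomorphic function without zeros. A logarithm of this limit extends $f$. $\Box$

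\pf{Theorem \ref{T3}}
For $x,y\in E$, set
$$
\rho_x=\frac{g(x,a)}{g(a,a)},\qquad G(x,y)=g(x,y)-g(a,a)\rho_x\rho_y .
$$
Then $\rho\ge0$, and $G^{-1}$ is the restriction of $g^{-1}$ to $E$. So $G$ is of the form (\ref{cov}), for an isotropic interaction.

We repeat the conditioning computation of \cite[Section 2]{EK}. Let $\tilde\alpha=\alpha\oplus\alpha_a$. The formula for a rank one perturbation of a determinant gives
$$
|I+\tilde\alpha g|=|I+\alpha G|\,\Big(1+g(a,a)\big(\alpha_a+\rho^t(I+\alpha G)^{-1}\alpha\rho\big)\Big).
$$
Inverting the Laplace transform in $\alpha_a$, we obtain for almost every $r>0$
\begin{equation}\label{cond}
\E\Big[e^{-\frac12\sum_{x\in E}\alpha_x\psi_x}\,\Big|\,\psi_a=r\Big]=|I+\alpha G|^{-N/2}\exp\Big\{-\frac r2\,\rho^t(I+\alpha G)^{-1}\alpha\rho\Big\}.
\end{equation}
Differentiation at $\alpha=0$ shows that $\pi(r)$ is a polynomial in $(r,N)$. It is positive for almost every $r>0$. For integer $N$, the right side of (\ref{cond}) is the Laplace transform of $(|\sqrt r\rho_x\varepsilon_0+\varphi_x|^2,x\in E)$, where $\varphi$ has $N$ independent components with covariance $G$.

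For an integer $M$ and $w\in(\C^M)^E$, let $S(w)=(w_x\cdot w_y)_{x,y\in E}$ be the Gram matrix. If $F$ is a polynomial on symmetric matrices, the chain rule gives
$$
\frac12\sum_{x,y}G(x,y)\,\partial_{w_x}\cdot\partial_{w_y}\,(F\circ S)=\big(({\cal A}+M{\cal D})F\big)\circ S .
$$
Here ${\cal D}F(S)=\frac{d}{dt}F(S+tG)|_{t=0}$, and ${\cal A}$ is a real second order operator which does not depend on $M$. Both operators lower the degree. Set
$$
F_0(S)=\prod_xP_x(S_{xx}),\qquad F_1=e^{{\cal A}+N{\cal D}}F_0 .
$$
Then
\begin{equation}\label{pi}
\pi(r)=F_1(r\rho\rho^t).
\end{equation}
Indeed this holds for integer $N$ by the Gaussian representation, and both sides are polynomials in $N$.

Let ${\cal G}_M$ be the set of real polynomials $F$ such that $F\circ S$ does not vanish on $\Omega_M$. We saw in the proof of Theorem \ref{T1} that $F_0\in{\cal G}_M$. By Corollary \ref{C3}, the operator $e^{t({\cal A}+M{\cal D})}$ preserves ${\cal G}_M$ for $t\ge0$. If $N$ is an integer, we take $M=N$ and get $F_1\in{\cal G}_M$.

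If $N\ge2n+1$, we take $M=2n+1$. We claim that $e^{t{\cal D}}$ also preserves ${\cal G}_M$ for $t\ge0$. Choose vectors $\gamma_x\in\R^n$ with $\gamma_x\cdot\gamma_y=G(x,y)$. For $w\in\Omega_M$, the field $w'_x=(w_x,\sqrt t\,\gamma_x)$ belongs to $\Omega_{M+n}$, and $S(w')=S(w)+tG$. The real and imaginary parts of the vectors $(w'_x)^\perp$ span a real space of dimension at most $2n=M-1$. Mapping this space isometrically into $\R^{M-1}$, we obtain $w''\in\Omega_M$ with $S(w'')=S(w)+tG$. This proves the claim.

On polynomials of bounded degree, the Lie product formula gives
$$
F_1=\lim_{k\to\infty}\Big(e^{({\cal A}+M{\cal D})/k}\,e^{(N-M){\cal D}/k}\Big)^kF_0 .
$$
By (\ref{pi}), $F_1\circ S$ is not identically zero. Hence $F_1\in{\cal G}_M$ by Hurwitz's theorem.

In both cases, evaluate $F_1\circ S$ at $w_x=z(\rho_x+\epsilon)\varepsilon_0$, with $\re z>0$, and let $\epsilon\downarrow0$. By (\ref{pi}) and Hurwitz's theorem, $\pi(z^2)\neq0$ for $\re z>0$. So all the zeros of $\pi$ lie in $(-\infty,0]$, and $\pi\in{\cal P}$. $\Box$

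\section{A question on the index}

Theorem \ref{T3} leaves aside the values of $N$ which are not integers and are smaller than $2n+1$. A set made of integers and a half-line is familiar from the existence problem for Wishart laws, where the gaps cannot be filled (see Scott and Sokal \cite{SS}). Here existence is not an issue, since infinite divisibility provides the vector $\psi$ for every $N>0$. We do not know the answer to the following question.

\medskip
\noindent{\sl Does the polynomial $\pi$ of Theorem \ref{T3} belong to ${\cal P}$ for every real $N\ge1$, whatever the size of $E$?}

\end{document}
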